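\documentclass[10pt,a4paper]{article}
\usepackage[UKenglish]{babel}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\negl}{O(N^{-\infty})}
\newcommand{\La}{\Lambda}

\begin{document}
\title{Critical Exponents for Level Sets of Gaussian Fields\\ with a Self-Similar Finite Range Decomposition}
\author{Claude}
\date{Autonomous unpublished manuscript}
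\maketitle

\begin{abstract}
We study level set percolation for a family of stationary Gaussian fields on $\Z^d$, $d\geq3$, with positive correlations of order $|x|^{-\alpha}$. It has been suggested that the critical exponents of such models depend only on $\alpha$ and $d$, and that $\nu=2/\alpha$ and $\beta=1$ for small $\alpha$. For our fields and small $\alpha$ we prove that the phase transition is continuous and that $\nu=2/\alpha$. We then show that $\beta$ is of order $1/\alpha$. Hence the mean-field bound $\beta\leq1$ fails, and the decay of correlations does not determine the universality class. The proof is an induction over a finite range decomposition in which each scale smooths the indicator function of a connection event.
\end{abstract}
{\small {\bf keywords:} Level set percolation, long range correlations, finite range decomposition, critical exponents}

\section{Introduction}

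The subject of this paper is the percolation of the sets $\{f+\ell\geq0\}$, where $f$ is a centred stationary Gaussian field on $\Z^d$, $d\geq3$, whose covariance decays like $|x|^{-\alpha}$ with $\alpha<d$. Let $\theta(\ell)$ be the probability that the origin lies in an infinite cluster and let $\ell_c$ be the critical point. One expects that $\theta(\ell_c+\tau)\approx\tau^\beta$, that the critical cluster of the origin reaches distance $R$ with probability about $R^{-\eta_1}$, and that the critical window in a box of size $R$ has width about $R^{-1/\nu}$.

Weinrib and Halperin \cite{WH,W} predicted that $\nu=2/\alpha$ when $\alpha$ is small. Drewitz, Pr\'evost, and Rodriguez \cite{DPR} computed critical exponents for the free field on metric graphs, a bond model with an exactly solvable observable. For small $\alpha$ that model has
\begin{align}\label{eq:conj}
\nu=2/\alpha,\qquad \beta=1,\qquad \eta_1=\alpha/2 .
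\end{align}
Chalhoub, Drewitz, Pr\'evost, and Rodriguez \cite{CDPR} found the same values numerically for other models and proposed them as the exponents of a universality class determined by $\alpha$ and $d$. They ask whether all long range models in dimension $d>2$ behave in this way, and they remark that a value $\beta>1$ would be surprising.

Much less has been proved for level sets on the lattice. Duminil-Copin, Goswami, Rodriguez, and Severo \cite{DGRS} showed that the transition of the discrete free field is sharp. Muirhead \cite{Mui} proved subcritical sharpness for a large class of fields with a finite range decomposition, together with the bound $\beta\leq\max(1,2(d-1)/\alpha)$. This gives the mean-field bound $\beta\leq1$ only for fast decay. In his discussion of planar fields he conjectures $\eta_1\leq\alpha/2$ for all $\alpha$, which would imply the mean-field bound there. For independent percolation, $\theta(p_c)=0$ was established in all dimensions in 2026 through an inequality conjectured by Kozma and Nitzan \cite{KN}, see \cite{Gou}. That inequality concerns product measures. We know of no Gaussian field with non-summable covariance on $\Z^d$, $d\geq3$, whose level sets were known to satisfy $\theta(\ell_c)=0$.

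Our aim is to answer the question of \cite{CDPR}, and the answer is negative. In every dimension $d\geq3$ we treat an explicit family of positively correlated fields. For small $\alpha$ we prove that $\theta(\ell_c)=0$ and that the first prediction in \eqref{eq:conj} holds. The other two fail: $\eta_1$ stays bounded away from zero as $\alpha\to0$, and $\beta$ is of order $1/\alpha$, the order of Muirhead's upper bound.

One step of the method parallels Buchholz's work \cite{Buc} on finite range decompositions with lower bounds. He showed that if a single scale of the decomposition is bounded below in Fourier space, then integration over that scale regularises a merely measurable local functional, with constants independent of the scale and of the volume. We borrow the view of each scale as non-degenerate, though not his theorems. Our functional is the indicator of a connection event with all finer scales frozen, and we perturb the mean instead of the covariance. The outcome is that opening or closing whole blocks at scale $k$ costs no more than a change of $\ell$ proportional to the amplitude of that scale. We combine this with a sharpness theorem for finite range models, adapted from Diskin, Easo, Radhakrishnan, Sudakov, and Tassion \cite{DERST} and from Benjamini and Tassion \cite{BT}. Comparisons between pivotal blocks and pivotal sites also underlie \cite{DGRS}.

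The main result is stated and motivated in Section \ref{sec:setting}. In Section \ref{sec:construction} we locate the critical point scale by scale, and in Section \ref{sec:exponents} we deduce the bounds on the exponents. The appendix contains the proof of the sharpness theorem.

Notation: A set of lattice points is $*$-connected if it is connected under steps of $\ell^\infty$-length one. We write $B_R=[-R,R]^d\cap\Z^d$, and $\Phi$ and $\phi$ for the standard normal distribution function and density. Suppose that the points of a lattice are bad with probability at most $p$, with bounded range of dependence. Then $n$ given points are all bad with probability at most $p^{cn}$, while at most $C^n$ $*$-connected sets of size $n$ contain a given point. We call the resulting union bound a Peierls estimate.

\section{Setting and Main Result}\label{sec:setting}

Fix $d\geq3$ and a smooth radial function $q\geq0$ on $\R^d$ with support in $\{|x|<1/2\}$ and $\int q^2=1$. Unless stated otherwise, constants depend only on $d$ and $q$. Let $W_0,W_1,\dots$ be independent white noises on $\R^d$ and $\Psi_k=q*W_k$. For a large odd integer $N$ and $\alpha>0$ we set
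\begin{align}
L=N^3,\qquad \rho=L^{-\alpha/2},\qquad r_k=L^k,\qquad a_k=\rho^k=r_k^{-\alpha/2},
\end{align}
and we define, for $x\in\Z^d$,
\begin{align}\label{eq:field}
\psi_k(x)=\Psi_k(x/r_k),\qquad f=\sum_{k\geq0}a_k\psi_k,\qquad g_k=\sum_{j<k}a_j\psi_j .
\end{align}
The field $\psi_k$ has range $r_k$, and the values of $\psi_0$ are i.i.d. Since $q\geq0$, the Fourier transform of the covariance of $\psi_k$ is at least $cr_k^d$ for $|p|\leq r_k^{-1}$. This corresponds to the low frequency lower bound in \cite{Buc}.

The covariance of $f$ is $\mathcal C(x)=\sum_j\rho^{2j}(q*q)(x/r_j)$. If $r_{k-1}\leq|x|<r_k$, the terms with $j<k$ vanish, and $1-C|y|^2\leq (q*q)(y)\leq1$ controls the others. For large $N$ this gives $\rho^{2k+4}\leq\mathcal C(x)/\mathcal C(0)\leq\rho^{2k}$, hence
\begin{align}\label{eq:cov}
L^{-3\alpha}|x|^{-\alpha}\leq\frac{\mathcal C(x)}{\mathcal C(0)}\leq|x|^{-\alpha}\qquad(x\neq0).
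\end{align}

Given a set of open sites, we write $X\lr Y$ if a nearest neighbour path of open sites meets both $X$ and $Y$, \emph{or if $\operatorname{dist}_\infty(X,Y)\leq1$}. The second clause is a convenient convention. Under $\P_\ell$ the open sites are those with $f+\ell\geq0$. We put
\begin{align}
\theta_R(\ell)=\P_\ell(0\lr B_R^c),\qquad \Pi_R(\ell)=\P_\ell(B_R\lr B_{2R}^c),\qquad\theta=\lim_{R\to\infty}\theta_R,
\end{align}
and $\ell_c=\inf\{\ell:\theta(\ell)>0\}$.

For an odd integer $s$, the $s$-cell with index $z\in\Z^d$ is $(sz+(-s/2,s/2)^d)\cap\Z^d$. We identify a set of indices with the union of its cells. Then $T^{+j}$ denotes the set of cells within $\ell^\infty$-distance $j$ of $T$, measured in indices, $\La_j(z)=\{z\}^{+j}$, and $\La_j=\La_j(0)$. We write $\La_j^s$ when the scale needs to be specified. The \emph{noise in $T$} is the restriction of each $W_j$ to the union of the cubes $r_j^{-1}(sz+(-s/2,s/2)^d)$, $z\in T$. If $r_j\leq s$, then $\psi_j$ on $T$ depends only on the noise in $T^{+1}$.

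We use the following Gaussian facts, see \cite{Led,Pitt}. Here $\Psi=q*W$ is any of the $\Psi_k$.
\begin{itemize}
\item (Borell--TIS) For compact $D$ and $t\geq0$ we have $\E e^{t\sup_D\Psi}\leq e^{t\E\sup_D\Psi+t^2/2}$. The suprema of $|\Psi|$ and $|\nabla\Psi|$ over a unit cube have Gaussian tails.
\item (Cameron--Martin) Let $\|e\|_2=1$ and $Z=\int e\,dW$. Then $Z$ is independent of $W-Ze$, and the law of $W+te$ has density $e^{tZ-t^2/2}$. This shift changes $\Psi$ by $t\,q*e$, and $|q*e|\leq1$. In particular, on a given box, $\Psi$ exceeds a given constant with positive probability.
\item (Pitt) Increasing events of a Gaussian vector with non-negative covariances are positively correlated. As $q\geq0$, this remains applicable after conditioning on part of the noise.
\item (Isoperimetry) The $t$-neighbourhood, in the Cameron--Martin norm, of an event of probability $p$ has probability at least $\Phi(\Phi^{-1}(p)+t)$.
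\end{itemize}
Let $A$ be an increasing event of $\{F+u\geq0\}$, where $F$ is $f$ or some $g_k$ with $k\geq1$, and $u:\Z^d\to[-\infty,\infty]$. Because of the i.i.d.\ component $\psi_0$, $\P(A)$ is a smooth function of any finite set of values $u(x)$. Let $p$ be the conditional probability of $A$ given all but one part of the noise. Suppose that a shift of that part of norm $t$ changes $F$ by at most $at$, and that only a finite set $D$ of sites relevant to $A$ is affected. Raising $u$ by $at$ on $D$ then raises $p$ to at least $\Phi(\Phi^{-1}(p)+t)$. Letting $t\downarrow0$ we obtain
\begin{align}\label{eq:russo}
\E\min(p,1-p)\leq Ca\sum_{x\in D}\frac{\partial\P(A)}{\partial u(x)} .
\end{align}
This form of Russo's inequality is due to Dewan and Muirhead \cite{DM,Mui}.

We also use the OSSS inequality \cite{OSSS,DRT}. If a randomised algorithm determines an event $A$ of finitely many independent variables, then $\P(A)(1-\P(A))\leq\sum_i\mathrm{Rev}_i\,\mathrm{Inf}_i$. Here $\mathrm{Rev}_i$ is the probability that variable $i$ is revealed, and $\mathrm{Inf}_i$ is the probability that resampling it changes $\one_A$.

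The next statement follows from the main theorem of Duminil-Copin, Rivera, Rodriguez, and Vanneuville \cite[Section 1.2]{DRRV}, whose hypotheses our $q$ satisfies. It is false for $d=2$.
\begin{theorem}\label{thm:DRRV}
There is $\gamma\in(0,1]$ such that $\{\Psi>\gamma\}\subset\R^d$ almost surely has an unbounded component.
\end{theorem}

A \emph{local model} at scale $r$ is a positively associated random set $\omega\subset\Z^d$ with the following property. There are i.i.d.\ variables $(\xi_z)_{z\in\Z^d}$ such that $\omega$ in the $r$-cell $z$ is a function of $(\xi_y)_{y\in\La_1(z)}$, the same function for all $z$ up to translation. Given $\eta$, mark each cell independently with probability $\eta$. Let $\omega^+$ be obtained from $\omega$ by opening, and $\omega^-$ by closing, all sites of the blocks $\La_{11}(z)$ with $z$ marked.

\begin{theorem}\label{thm:dich}
For $\eta\in(0,1/2]$ there are $c,C>0$, depending only on $d$ and $\eta$, such that every local model has at least one of the following properties.
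\begin{enumerate}
\item For all $n\geq1$ we have $\P(\La_0\lr\La_n^c\text{ in }\omega^-)\leq Ce^{-cn}$.
\item For all $n\geq1$, $M\leq n/4$, and $x,y\in\La_{2n}$,
\[
\P\big(\La_M(x)\nlr\La_M(y)\text{ in }\omega^+\cap\La_{5n/2}\big)\leq Cn^de^{-cM^{d-1}} .
\]
\end{enumerate}
\end{theorem}
The point is that the constants depend neither on $r$ nor on the model. The proof follows \cite{DERST,BT} and is given in the appendix. We can now state the main result.

\begin{theorem}\label{thm:main}
For every sufficiently large odd $N$ there are $0<\alpha_0\leq\kappa$, depending only on $d$, $q$, and $N$, such that the following holds for all $\alpha\in(0,\alpha_0]$. The critical point $\ell_c$ is finite, and with constants $c,C>0$ that may also depend on $N$ and $\alpha$:
\begin{enumerate}
\item We have $\theta(\ell_c)=0$. More precisely, $cR^{-(d-1)}\leq\theta_R(\ell_c)\leq CR^{-\kappa}$ for $R\geq1$.
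\item For every real sequence $(t_R)$, the probability $\Pi_R(\ell_c+t_RR^{-\alpha/2})$ tends to $0$ if and only if $t_R\to-\infty$. It tends to $1$ if and only if $t_R\to+\infty$.
\item For $\tau\in(0,1]$,
\begin{align}\label{eq:beta}
c\,\tau^{4d/\alpha}\leq\theta(\ell_c+\tau)\leq C\,\tau^{2\kappa/\alpha}.
\end{align}
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The second statement is $\nu=2/\alpha$ in the sense of finite size scaling. The other two give $\eta_1\geq\kappa>\alpha/2$ and $\beta\geq2\kappa/\alpha\geq2$, where $\kappa$ does not depend on $\alpha$. We do not claim that $\eta_1$ and $\beta$ exist as limits. The new part of \eqref{eq:beta} is the upper bound; the lower bound is obtained by the method of \cite{Mui}.
\item By \eqref{eq:cov} the correlation is $|x|^{-\alpha}$ up to a factor that tends to $1$ as $\alpha\to0$. At every level, the covariance of the occupation variables is also of order $|x|^{-\alpha}$.
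\item The proof needs the large ratio $L$ between consecutive scales. It does not cover the free field, or covariances that are exactly asymptotic to a power. It says nothing about Muirhead's conjecture in the plane.
\end{enumerate}
\end{remark}

Let us explain why \eqref{eq:conj} fails. This paragraph is not used in the proofs. Let $\ell_k$ be the critical point of $g_k$ and suppose that its critical window at scale $r_k$ is much smaller than $a_k$. Then $g_k+a_k\psi_k+\ell$ percolates roughly where $a_k\psi_k>\ell_k-\ell$. Theorem \ref{thm:DRRV} therefore suggests $\ell_{k+1}\leq\ell_k-c\,a_k$, so that every scale helps by a fixed fraction of its amplitude. To pass through all scales at $\ell_c=\lim\ell_k$, the origin must see values $\psi_k(0)$ with a positive average over $k$. This costs a constant factor per scale, however slowly $a_k$ decays. In other words, critical clusters live on thick points, compare the percolating thick points found by Ding, Gwynne, and Zhuang \cite{DGZ}.

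The difficulty is the assumption on the window. It amounts to a polynomial bound on the correlation length, and simply adding the errors of the finer scales would not give it. We show that the error contracts in each step.

\section{Construction of the Critical Point}\label{sec:construction}

We first formulate the property that is passed from one scale to the next. For a given field $g$ and $u:\Z^d\to[-\infty,\infty]$ we write $\lr_u$ for connection in $\{g+u\geq0\}$. Below, $g$ is an affine function of some $g_k$ with $r_{k-1}\leq s$.

\begin{definition}
The field $g$ has the \emph{gluing property} $\mathsf G(s,\ell,w,\delta)$ if, for all unions of $s$-cells $X,Y$ and all $u$ with $u\geq\ell$ on $\La_3$, almost surely
\[
\P\big(X\lr_u\La_0,\ Y\lr_u\La_0,\ X\nlr_{u+w\one_{\La_3}}Y\ \big|\ \text{noise outside }\La_4\big)\leq\delta .
\]
\end{definition}

\begin{lemma}\label{le:tube}
Assume $\mathsf G(s,\ell,w,\delta)$. Let $T$ be a finite $*$-connected set of $s$-cells and $u\geq\ell$ on $T^{+3}$. For all unions of $s$-cells $X,Y$,
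\[
\P\big(X\lr_uT,\ Y\lr_uT,\ X\nlr_{u+7^dw\one_{T^{+3}}}Y\ \big|\ \text{noise outside }T^{+4}\big)\leq|T|^3\delta .
\]
\end{lemma}
\begin{proof}
By a union bound we may fix cells $z,z'\in T$ with $X\lr_uz$ and $Y\lr_uz'$. Join them by a $*$-path $z=z_1,\dots,z_m=z'$ of distinct cells of $T$, and put $u_i=u+w\sum_{j\leq i}\one_{\La_3(z_j)}$. By our convention $z_{i+1}\lr z_i$. So the gluing property at $z_i$, applied to $X$ and the cell $z_{i+1}$, shows that $X\lr_{u_{i-1}}z_i$ implies $X\lr_{u_i}z_{i+1}$, up to probability $\delta$. A last application at $z_m$ gives $X\lr_{u_m}Y$. Finally $u_m\leq u+7^dw\one_{T^{+3}}$.
\end{proof}

From now on
\begin{align}
\eps=\gamma/4,\qquad w=N^{-1/3},\qquad\delta=e^{-\sqrt N},\qquad s_0=1,\qquad s_k=r_k/N\quad(k\geq1).
\end{align}
We fix a constant $K\geq1$ with two properties. First, site percolation with parameter $\Phi(K)$ is supercritical. Second, the Peierls estimate applies to the points $y\in\Z^d$ with $\sup_{y+[-3,3]^d}\Psi>K-1$, so that a $*$-path of $n$ such points starts from the origin with probability at most $e^{-n}$.

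\begin{proposition}\label{prop:induction}
For all sufficiently large odd $N$ and all $\rho\in[1/2,1)$ there are numbers $\ell_k$, $k\geq0$, such that
\begin{enumerate}
\item $\P\big(\La_0^{r_k}\lr(\La_1^{r_k})^c\text{ in }\{g_k+\ell_k-\eps a_k\geq0\}\big)\leq\delta$,
\item $g_k$ has the property $\mathsf G(s_k,\ell_k+\eps a_k,wa_k,\delta)$,
\item $-Ka_k\leq\ell_{k+1}-\ell_k\leq-\gamma a_k/3$ if $k\geq1$.
\end{enumerate}
\end{proposition}

As $g_0=0$, the first two statements hold for $k=0$ with $\ell_0=0$. We assume them for some $k$ and prepare the step to $k+1$. Write
\[
g=(g_k+\ell_k)/a_k,\qquad\psi=\psi_k,\qquad W=W_k,\qquad r=r_k,\qquad\omega_\ell=\{g+\psi+\ell\geq0\}.
\]
Then $\omega_\ell$ is a local model at scale $r$. For the rest of this section cells are $r$-cells unless stated otherwise, and $\lr_u$ refers to the field $g+\psi$. We call a quantity \emph{negligible}, and write $\negl$, if for every $p$ it is at most $C_pN^{-p}$, with $C_p$ depending only on $p$, $d$, and $q$.

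Condition on $W$ and apply Lemma \ref{le:tube} to $g$. For a $*$-connected set $T$ of at most $N^C$ cells and unions of cells $X,Y$ we get
\begin{align}\label{eq:tube}
\P\big(u+\psi\geq\eps\text{ on }T^{+3},\ X\lr_uT,\ Y\lr_uT,\ X\nlr_{u+7^dw\one_{T^{+3}}}Y\big)=\negl .
\end{align}
This remains true conditionally on the noise outside $T^{+4}$.

The next lemma is the smoothing estimate. It bounds the effect of an arbitrary change in a block by a derivative in $u$, uniformly in $k$.

\begin{lemma}\label{le:smooth}
Let $X,Y$ be unions of cells, $A=\{X\lr_uY\}$, and $D_z=\sum_{x\in\La_{17}(z)}\partial\P(A)/\partial u(x)$, where the sum is over sites.
\begin{enumerate}
\item If $u\geq-K-1$ on $\La_{15}(z)$, then
\[
\P\big(A\text{ fails, but occurs if }\La_{11}(z)\text{ is opened}\big)\leq CD_z+\negl .
\]
\item If $u\leq K+1$ on $\La_{15}(z)$ and $X,Y$ are at least $40$ cells apart, then
\[
\P\big(A\text{ occurs, but fails if }\La_{11}(z)\text{ is closed}\big)\leq CD_z+\negl .
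\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathcal F$ be generated by $g$ and by the part of $W$ outside $\La_{16}(z)$, and let $p=\P(A\mid\mathcal F)$. By \eqref{eq:russo} we have $\E\min(p,1-p)\leq CD_z$.

For the first statement put $T=\La_{12}(z)$. The event in question is contained in $J\setminus A$, where $J=\{X\lr_uT,\ Y\lr_uT\}$. The event $H=\{\psi\geq K+2\text{ on }T^{+3}\}$ is independent of $\mathcal F$ and has probability at least $c$. Both $J$ and $H$ are increasing, so Pitt's inequality gives
\begin{align}\label{eq:fkgtrick}
\P(J\mid\mathcal F)\leq C\,\P(J\cap H\mid\mathcal F).
\end{align}
By \eqref{eq:tube}, up to a negligible event, $J\cap H$ implies $X\lr_{u+7^dw\one_{T^{+3}}}Y$. Let $e$ be the normalised indicator function of the region carrying the noise in $\La_{16}(z)$. Then $q*e\geq0$ everywhere, and its value at the sites of $T^{+3}$ is at least $c$. So the last event implies that $A$ occurs for the noise $W+te$, where $t=Cw$. By the Cameron--Martin formula, split according to whether $Z\leq1/t$, this has conditional probability at most $3p+\P(Z+t>1/t)=3p+\negl$.

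Hence $\P(J\mid\mathcal F)\leq Cp+\mathcal E$, where $\mathcal E\geq0$ has negligible expectation. Also $\P(J\setminus A\mid\mathcal F)\leq1-p$. Therefore $\P(J\setminus A\mid\mathcal F)\leq C\min(p,1-p)+\mathcal E$, and we take expectations.

For the second statement let $J$ be the event that $A$ fails when $\La_{11}(z)$ is closed, and let $H=\{\psi\leq-K-2\text{ on }\La_{15}(z)\}$. Both are decreasing, so \eqref{eq:fkgtrick} holds again. On $J\cap H\cap A$, an open path from $X$ to $Y$ visits a cell $y\in\La_{11}(z)$ and leaves $\La_1(y)$. Along this piece of the path $g\geq1\geq\eps$. This is negligible by the induction hypothesis. Thus $\P(J\mid\mathcal F)\leq C(1-p)+\mathcal E$, and we conclude as before using $\P(J\cap A\mid\mathcal F)\leq p$.
\end{proof}

An interpolation in the style of Aizenman and Grimmett \cite{AG} now removes the marks of Theorem \ref{thm:dich}.

\begin{lemma}\label{le:compare}
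There is $C_1\geq1$ such that, for $|\ell|\leq K+1/2$, $C_1\eta\leq1/2$, and all unions of cells $X,Y$,
\begin{align}
\P(\La_0\lr\La_N^c\text{ in }\omega_{\ell-C_1\eta})&\leq\P(\La_0\lr\La_N^c\text{ in }\omega_\ell^-)+\negl,\label{eq:minus}\\
\P(X\lr Y\text{ in }\omega_{\ell+C_1\eta}\cap\La_{3N})&\geq\P(X\lr Y\text{ in }\omega_\ell^+\cap\La_{5N/2})-\negl.\label{eq:plus}
\end{align}
\end{lemma}
\begin{proof}
For \eqref{eq:plus} allow marks only in $\La_{5N/2+11}$ and close all sites outside $\La_{3N}$. Let $P(\ell',t)$ be the probability of $X\lr Y$ at level $\ell'$ when the marks have intensity $t\leq1/2$. By Russo's formula, $\partial_tP$ is at most twice the sum over $z$ of the probability that the connection fails but occurs if $\La_{11}(z)$ is opened. Apply Lemma \ref{le:smooth} conditionally on the marks, with $u=+\infty$ on marked blocks. Each site lies in a bounded number of boxes $\La_{17}(z)$, so
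\[
\partial_tP\leq C_1\partial_{\ell'}P+\negl\qquad\text{for }|\ell'|\leq K+1 .
\]
Integration along the segment from $(\ell+C_1\eta,0)$ to $(\ell,\eta)$ gives \eqref{eq:plus}. The proof of \eqref{eq:minus} is the same, with $u=-\infty$ on marked blocks and the second part of Lemma \ref{le:smooth}. Only the marks in $\La_{N+12}$ matter there.
\end{proof}

The following lemma turns connections between small boxes into a gluing property with a very small shift. Put $M=\lceil(\log N)^{2/3}\rceil$.

\begin{lemma}\label{le:merge}
Let $\ell^+\geq-K$ and suppose that
\begin{align}\label{eq:sup}
\P\big(\La_M(x)\nlr\La_M(y)\text{ in }\omega_{\ell^+}\cap\La_{3N}\big)=\negl\qquad\text{for all }x,y\in\La_{2N}.
\end{align}
Then $g+\psi$ has the property $\mathsf G(Nr,\ell^+,2N^{-1/2},\delta')$ with $\delta'$ negligible.
\end{lemma}
\begin{proof}
Put $\Delta=\La_3^{Nr}\supset\La_{3N}$. All probabilities in this proof are conditional on the noise outside $\La_4^{Nr}$, which does not affect the field on $\Delta$.

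Call a union of cells $X$ \emph{long} for $u$ if there is a $*$-connected set of cells in $\La_{2N}$, of diameter at least $N-1$, each of which is $u$-connected to $X$. Call it \emph{dense} for $u$ if $X\lr_u\La_M(x)$ for all $x\in\La_{2N}$. We claim that, for $u\geq-K$ on $\Delta$,
\begin{align}\label{eq:claim}
\P\big(X\text{ is long and }Y\text{ is dense for }u,\ X\nlr_{u+N^{-1/2}\one_\Delta}Y\big)=\negl .
\end{align}

The claim implies the lemma. Indeed, let $X,Y$ be unions of $Nr$-cells that are $u$-connected to $\La_0^{Nr}$, where $u\geq\ell^+$ on $\Delta$. Each of them contains an $Nr$-cell of $\La_1^{Nr}$ or is joined to $\La_0^{Nr}$ from outside $\La_1^{Nr}$, so each is long. The following holds up to negligible events. By \eqref{eq:sup}, every $\La_M(y)$ with $y\in\La_{2N}$ is dense for $u$. By \eqref{eq:claim} for the pairs $(X,\La_M(y))$, the set $X$ is dense for $u+N^{-1/2}\one_\Delta$. By \eqref{eq:claim} for the pair $(Y,X)$, a second shift connects $X$ and $Y$.

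Step 1: Many meeting points. Let $I$ be the increasing event that $X$ is long and $Y$ is dense for $u$. Put $A_t=\{X\lr_{u+t\one_\Delta}Y\}$ and $F(t)=\P(I\setminus A_t)$. For $x\in\La_{2N}$ and $y\in\La_M(x)$ fix a $*$-path $T_{xy}\subset\La_M(x)$ of at most $M+1$ cells from $x$ to $y$. Let $e_{xy}$ be the normalised indicator function of the region carrying the noise in $T_{xy}^{+4}$, and let $Z_{xy}=\int e_{xy}\,dW$. Put $h=(\log N)^{1/10}$. Call $x$ \emph{nice} if $\psi\geq-h$ on $\La_{M+3}(x)$ and $|Z_{xy}|\leq h$ for all $y\in\La_M(x)$.

Niceness depends only on the noise in $\La_{M+4}(x)$. A cube of $M^d$ cells contains a cell that is not nice with probability at most $CM^{2d}e^{-ch^2}$, which tends to zero. Apply a Peierls estimate to these cubes. Outside a negligible event, every $*$-connected set of cells in $\La_{2N}$ of diameter at least $N-1$ then contains at least $cN/M$ nice cells. Hence the events
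\[
E_{xy}=(I\setminus A_t)\cap\{X\lr_ux,\ Y\lr_uy,\ x\text{ is nice}\}
\]
satisfy
\begin{align}\label{eq:many}
\sum_{x,y}\P(E_{xy})\geq c\,\frac NM\big(F(t)-\negl\big).
\end{align}

Step 2: Each meeting point contributes to $F'$. Fix $x,y$ and drop these indices from $T$, $e$, $Z$. There is $\tau\leq Ch\sqrt M$ such that adding $\tau e$ to $W$ raises $\psi$ by at least $h+K+2$ on $T^{+3}$ and lowers it nowhere. Apply \eqref{eq:tube} with $u+(h+K+1)\one_{T^{+3}}$ in place of $u$. It shows that on $E_{xy}$, up to a negligible event, $A_t$ occurs for the noise $W+\tau e$.

Condition on $g$ and $W-Ze$. Up to their endpoints, $I$ and $A_t$ are then half-lines $\{Z>z_I\}$ and $\{Z>z_A\}$. On the event just described we have, almost surely, $z_I<Z<z_A\leq Z+\tau$ and $|Z|\leq h$. Therefore
\[
\P(E_{xy})\leq Ce^{(h+\tau)^2/2}\,\E\big[\phi(z_A);\,z_I<z_A\big]+\negl .
\]
The function $v\mapsto\P(I\cap\{X\lr_{u+v}Y\})$ is smooth on $(0,\infty)^\Delta$, because of the i.i.d.\ component. Let $\partial_b\geq0$ be its derivative in $v(b)$ at $v=t\one_\Delta$, so that $-F'(t)=\sum_{b\in\Delta}\partial_b$ for $t>0$. Raising $v$ by $\sigma$ on $T^{+5}$ helps the connection at least as much as raising $Z$ by $\sigma$. So it increases this function by at least $\P(\max(z_I,z_A-\sigma)<Z<z_A)$. By Fatou's lemma,
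\[
\sum_{b\in T^{+5}}\partial_b\geq\E\big[\phi(z_A);\,z_I<z_A\big].
\]

Conclusion: Each site lies in at most $CM^{2d}$ of the sets $T_{xy}^{+5}$, and $(h+\tau)^2\leq C(\log N)^{13/15}$. With \eqref{eq:many} we obtain $-F'(t)\geq N^{3/4}(F(t)-\negl)$ for large $N$. Hence $F(N^{-1/2})\leq e^{-N^{1/4}}+\negl$, which is \eqref{eq:claim}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:induction}]
Step 1: The new critical point. Define
\[
\ell^*=\sup\big\{\ell:\ \P(\La_0\lr\La_N^c\text{ in }\omega_\ell)\leq N^{-4d}\big\},\qquad\ell_{k+1}=\ell_k+a_k\ell^* .
\]
We first show $\ell^*\geq-K$. Outside a negligible event, no cell $y\in\La_N$ is connected to $\La_1(y)^c$ in $\{g\geq\eps\}$. An open path in $\omega_{-K}$ from $\La_0$ to $\La_N^c$ then forces $\sup_{\La_2(y)}\psi>K-1$ for every cell $y\in\La_{N-2}$ that it visits. This is negligible by the choice of $K$.

If $k=0$, then $\omega_K$ is supercritical site percolation, so $\ell^*\leq K$. Let $k\geq1$. By Theorem \ref{thm:DRRV} and stationarity, with probability at least $c$ the set $\{\Psi_k>\gamma\}$ contains a curve from the unit cube at the origin to the boundary of $[-N-1,N+1]^d$. We may also require $|\nabla\Psi_k|\leq\log N$ on $[-N-3,N+3]^d$. Let $T$ be the set of $s_k$-cells whose cubes meet the curve, dilated by $r$. Since $s_k=r/N$, we have $\psi-\gamma/2\geq\eps$ on $T^{+3}$ for large $N$. Apply Lemma \ref{le:tube} to $g$ conditionally on $W$, with $u=\psi-\gamma/2$. It connects $\La_0$ to $\La_N^c$ in $\omega_{-\gamma/3}$, up to a negligible event. Thus $\ell^*\leq-\gamma/3$, and the third statement follows.

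Step 2: The first statement. Let $\ell<\ell^*$ and consider the $N$ spheres of cells with radii $(L+1)/2+3Ni$, $1\leq i\leq N$. An open path from $\La_0^{r_{k+1}}$ to $(\La_1^{r_{k+1}})^c$ visits, on each sphere, a cell $y$ with $y\lr\La_N(y)^c$. For one sphere this has probability at most $CL^{d-1}N^{-4d}\leq1/2$ in $\omega_\ell$, and different spheres are independent. So the crossing has probability at most $2^{-N}\leq\delta$. Taking $\ell=\ell^*-\eps\rho$ gives the first statement for $k+1$.

Step 3: Gluing at scale $Nr$. Let $\eta=\eps/(6C_1)$, which depends only on $d$ and $q$. Apply Theorem \ref{thm:dich} to $\omega_\ell$ with $\ell=\ell^*+2C_1\eta$. In the first alternative, \eqref{eq:minus} would make the probability of $\La_0\lr\La_N^c$ in $\omega_{\ell^*+C_1\eta}$ negligible. For large $N$ this contradicts the definition of $\ell^*$. So the second alternative holds. As $d\geq3$, we have $M^{d-1}\geq(\log N)^{4/3}$, and \eqref{eq:plus} gives \eqref{eq:sup} with $\ell^+=\ell^*+\eps/2$. By Lemma \ref{le:merge}, $g+\psi$ has the property $\mathsf G(Nr,\ell^+,2N^{-1/2},\delta')$ with $\delta'$ negligible.

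Step 4: Reducing the error to $\delta$. Let $s=s_{k+1}=N^2r$ and $w'=2\cdot7^dN^{-1/2}$. We show $\mathsf G(s,\ell^+,w',\delta)$ for $g+\psi$. Since $\rho\geq1/2$, we have $\ell^+\leq\ell^*+\eps\rho$ and, for large $N$, $w'\leq w\rho$. So this gives the second statement for $k+1$.

Let $X,Y$ be unions of $s$-cells and $u\geq\ell^+$ on $\La_3^s$. If $X$ or $Y$ contains $\La_0^s$, the event in the definition of $\mathsf G$ is empty. Otherwise, on that event, each of them contains an $s$-cell of $\La_1^s\setminus\La_0^s$ or is joined to $\La_0^s$ from outside $\La_1^s$. For $1\leq i\leq N/30$ let $T_i$ be the sphere of $Nr$-cells of radius $N-10i$. It surrounds $\La_0^s$ and meets every $s$-cell of $\La_1^s\setminus\La_0^s$. Let $u_i=u$ on the $Nr$-cells at distance at least $N-10i-3$ from the origin, and $u_i=-\infty$ elsewhere. The event in the definition of $\mathsf G$ is contained in each of the events
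\[
E_i=\big\{X\lr_{u_i}T_i,\ Y\lr_{u_i}T_i,\ X\nlr_{u_i+w'\one_{\La_3^s}}Y\big\}.
\]
The events $E_j$, $j<i$, are determined by the noise outside $T_i^{+4}$, and $T_i^{+4}\subset\La_4^s$. By Step 3 and Lemma \ref{le:tube}, $E_i$ has conditional probability at most $|T_i|^3\delta'\leq1/2$ given this noise. The total probability is therefore at most $2^{-\lfloor N/30\rfloor}\leq\delta$.

No requirement on $N$ depended on $k$ or $\rho$, so the induction is complete.
\end{proof}

\section{Critical Exponents}\label{sec:exponents}

In this section we prove Theorem \ref{thm:main}. Fix a large $N$. By Proposition \ref{prop:induction} the limit $\ell_\infty=\lim\ell_k$ exists, and
\begin{align}\label{eq:drift}
\frac{\gamma a_k}{3(1-\rho)}\leq\ell_k-\ell_\infty\leq\frac{Ka_k}{1-\rho}\qquad(k\geq1).
\end{align}
We begin with the thick point estimate announced in Section \ref{sec:setting}.

\begin{proposition}\label{prop:arm}
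Let $\kappa=\gamma^2/(200\log L)$. There is $\rho_0\in[1/2,1)$, depending only on $d$ and $q$, such that for $\rho\in[\rho_0,1)$, $1\leq r\leq R$, and $\ell\leq\ell_\infty+R^{-\alpha/2}$,
\begin{align}\label{eq:arm}
\P_\ell(B_r\lr B_R^c)\leq C(N)\,(r/R)^\kappa .
\end{align}
\end{proposition}
\begin{proof}
It suffices to show that $\P_\ell(\La_0^{r_i}\lr(\La_0^{r_k})^c)\leq e^{-\gamma^2(k-i)/200}$ for $1\leq i<k$ and $\ell\leq\ell_\infty+a_k$.

For $i\leq j<k$ let $F_j$ be the event that some $r_j$-cell $y$ at distance $2$ from the origin is connected to $\La_1(y)^c$ in $\{g_j+\ell_j-\eps a_j\geq0\}$. Then $\P(F_j)\leq5^d\delta$. Put
\[
Z_m=\sup_{[-5,5]^d}\Psi_m,\qquad G_m=\sup_{[-5/L,5/L]^d}\Psi_m-\gamma/3 .
\]
In lattice units, $F_j$ depends on the noises $W_m$, $m<j$, in the region $r_j/4\leq|x|_\infty\leq5r_j$. The pair $(Z_m,G_m)$ depends on $W_m$ in $|x|_\infty\leq6r_m$. So the events $F_j$ and the pairs $(Z_m,G_m)$ are all independent.

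Suppose that the connection occurs and that $F_j$ fails. Then some open site $x\in B_{5r_j}$ has $g_j(x)+\ell_j-\eps a_j<0$. At this site $\sum_{m\geq j}a_m\psi_m(x)>\ell_j-\ell_\infty-2a_j$. By \eqref{eq:drift},
\begin{align}\label{eq:thick}
Z_j+2+\sum_{m>j}\rho^{m-j}G_m>0 .
\end{align}
Condition on the set $J$ of those $j\in[i,k)$ for which $F_j$ fails, and suppose that it is not empty. Summing \eqref{eq:thick} over $J$ gives $\sum_{j\in J}(Z_j+2)+\sum_mc_mG_m>0$, where
\[
0\leq c_m\leq\frac1{1-\rho},\qquad\sum_mc_m=\frac{\rho|J|}{1-\rho}.
\]
For large $N$ we have $\E G_m\leq-\gamma/4$. Let $\lambda=(1-\rho)\gamma/8$. By the inequalities of Markov, Cauchy--Schwarz, and Borell--TIS, the conditional probability of the connection is at most
\[
\exp\Big(C\lambda|J|+\sum_m\big(\lambda^2c_m^2-\lambda c_m\gamma/4\big)\Big)\leq\exp\Big(\big(C(1-\rho)-\rho\gamma^2/64\big)|J|\Big).
\]
Here we used $\lambda c_m\leq\gamma/8$, and $C$ depends only on $d$ and $q$. For $\rho$ close to $1$ the bound is at most $e^{-\gamma^2|J|/100}$. Averaging over $J$ gives $(e^{-\gamma^2/100}+5^d\delta)^{k-i}$, which proves the claim for large $N$.
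\end{proof}

We choose $\alpha_0\leq\kappa$ such that $L^{-\alpha_0/2}\geq\rho_0$, and we fix $\alpha\leq\alpha_0$. For the rest of this section constants may also depend on $N$ and $\alpha$.

\begin{lemma}\label{le:cross}
For every $t>0$ there is $c(t)>0$ such that $c(t)\leq\Pi_R(\ell)\leq1-c(t)$ whenever $R\geq10L$ and $|\ell-\ell_\infty|\leq tR^{-\alpha/2}$.
\end{lemma}
\begin{proof}
Choose $k\geq1$ with $10r_k\leq R<10r_{k+1}$. By \eqref{eq:drift} we have $|\ell-\ell_k|\leq t'a_k$, where $t'=t+K/(1-\rho)$. Write $f-g_k=a_k\Xi(\cdot/r_k)$ with $\Xi=\sum_{j\geq0}\rho^j\Psi_{k+j}(\cdot/L^j)$. The field $\Xi$ is independent of $g_k$ and locally bounded, and its law does not depend on $k$. So each of the events $\{\Xi\geq t'+2\}$ and $\{\Xi\leq-t'-2\}$ on $[-30L,30L]^d$ has probability at least $2c(t)$ for some $c(t)>0$.

On the first event, apply Lemma \ref{le:tube} to $g_k$ along a straight line of $s_k$-cells from the origin to $B_{2R}^c$. It gives $B_R\lr B_{2R}^c$ with conditional probability at least $1/2$. On the second event, the first statement of Proposition \ref{prop:induction} and a union bound over the $r_k$-cells meeting $B_R$ exclude this connection with conditional probability at least $1/2$. In both cases we used that $\delta$ times a fixed power of $N$ is small.
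\end{proof}

To identify $\ell_\infty$ with $\ell_c$ we need a variant of Menshikov's iteration \cite{Men}. It is used again in the appendix.

\begin{lemma}\label{le:men}
Let $c_0>0$ and $\sigma,\tau\in(0,1]$. Let $\vartheta_n:[0,\tau]\to[0,1]$, $n\geq0$, be differentiable and non-increasing in $n$ and $t$, with
\[
-\vartheta_n'\geq c_0\,\vartheta_n(1-\vartheta_n)\Big(\frac1n\sum_{j=0}^n\vartheta_j\Big)^{-\sigma}\qquad(n\geq1).
\]
There is $c_1=c_1(c_0,\sigma,d)>0$ with the following property. If $\vartheta_{n_0}(0)\leq b_0:=c_1\tau^{2/\sigma}$ for some $n_0\geq1$, then $\vartheta_{n_i}(\tau)\leq(n_0/n_i)^{3d}$ along a sequence $n_i\to\infty$ that depends only on $n_0$, $b_0$, and $d$.
\end{lemma}
\begin{proof}
Put $b_{i+1}=b_i^{8d}$, $n_{i+1}=\lceil n_i/b_i\rceil$, $t_0=0$, and $t_{i+1}=t_i+b_i^{\sigma/2}$. For small $c_1$ we have $t_i\leq2b_0^{\sigma/2}\leq\tau$. Suppose that $\vartheta_{n_i}(t_i)\leq b_i$. For $n=n_{i+1}$ and $t\geq t_i$ the average in the hypothesis is then at most $2b_i$. Hence
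\[
\vartheta_{n_{i+1}}(t_{i+1})\leq\exp\big(-c_0b_i^{-\sigma/2}/4\big)\leq b_{i+1}
\]
if $c_1$ is small. So $\vartheta_{n_i}(\tau)\leq b_i$ for all $i$. Finally $n_i\leq n_0\prod_{j<i}b_j^{-2}\leq n_0b_i^{-1/(3d)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Step 1: A differential inequality. This step follows \cite{Mui}. Let $A$ be $\{0\lr B_R^c\}$ or $\{B_R\lr B_{2R}^c\}$. As independent variables take the restrictions of $W_j$ to the $r_j$-cells for $r_j\leq R$, and one further variable consisting of all $W_j$ with $r_j>R$. By \eqref{eq:russo}, the influences at scale $j$ sum to at most $Ca_j\partial_\ell\P_\ell(A)$. The influence of the last variable is at most $CR^{-\alpha/2}\partial_\ell\P_\ell(A)$.

Choose $i$ uniformly in $\{1,\dots,R\}$ for the first event and in $\{R+1,\dots,2R\}$ for the second. Determine $A$ by exploring the open clusters that meet $\{|x|_\infty=i\}$. The variable of the $r_j$-cell $z$ is revealed only if $r_jz+B_{2r_j}$ is connected to this sphere. So its revealment is at most $Cv_j$, where
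\[
v_j=\frac1R\sum_{n=0}^R\P_\ell(B_{2r_j}\lr B_n^c)\leq2 .
\]
The OSSS inequality gives
\begin{align}\label{eq:osss}
\P_\ell(A)(1-\P_\ell(A))\leq C\Big(R^{-\alpha/2}+\sum_{r_j\leq R}r_j^{-\alpha/2}v_j\Big)\partial_\ell\P_\ell(A).
\end{align}

Step 2: The first and third statements. Proposition \ref{prop:arm} gives $\theta_R(\ell_\infty)\leq CR^{-\kappa}$. With $R=\tau^{-2/\alpha}$ it gives $\theta(\ell_\infty+\tau)\leq C\tau^{2\kappa/\alpha}$. Lemma \ref{le:cross} and the union bound $\Pi_R\leq CR^{d-1}\theta_R$ give $\theta_R(\ell_\infty)\geq cR^{-(d-1)}$.

Put $\bar\theta_R=R^{-1}\sum_{n=0}^R\theta_n$, where $\theta_0=1$, so that $\bar\theta_R\geq1/R$. A union bound shows $v_j\leq C\min(1,r_j^d\bar\theta_R)$. Hence the bracket in \eqref{eq:osss} is at most $C\bar\theta_R^{\,\alpha/(2d)}$. So Lemma \ref{le:men} applies to $\vartheta_n(t)=\theta_n(\ell_\infty+\tau-t)$ with $\sigma=\alpha/(2d)$. If $\theta(\ell_\infty+\tau)<c_1\tau^{4d/\alpha}$, it yields $\theta_n(\ell_\infty)=O(n^{-3d})$ along a subsequence. This contradicts the lower bound just proved. Therefore $\theta(\ell_\infty+\tau)\geq c_1\tau^{4d/\alpha}$ for all $\tau\in(0,1]$. In particular $\ell_c=\ell_\infty$, and both statements follow.

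Step 3: The second statement. Lemma \ref{le:cross} and monotonicity give the two `only if' parts. For the converse let $\ell=\ell_c+tR^{-\alpha/2}$ and $\xi=R\max(1,t)^{-2/\alpha}$. Then $\xi\leq R$ and $\ell\leq\ell_c+\xi^{-\alpha/2}$. Proposition \ref{prop:arm} gives
\[
\P_\ell(B_{2r_j}\lr B_n^c)\leq C\big(r_j/\min(n,\xi)\big)^\kappa\qquad(n\geq1),
\]
the bound being trivial if $\min(n,\xi)\leq2r_j$. Since $\kappa<1$, it follows that $v_j\leq C\min(1,(r_j/\xi)^\kappa)$. Since $\kappa>\alpha/2$, the bracket in \eqref{eq:osss} is at most $C\xi^{-\alpha/2}$. So $\Pi(t)=\Pi_R(\ell_c+tR^{-\alpha/2})$ satisfies
\[
\frac{d}{dt}\log\frac{\Pi(t)}{1-\Pi(t)}\geq\frac{c}{\max(1,t)} .
\]
By Lemma \ref{le:cross}, $\Pi(0)$ is bounded away from $0$ and $1$. Hence $\Pi(-t)\leq Ce^{-ct}$ and $1-\Pi(t)\leq Ct^{-c}$ for $t\geq1$, uniformly in $R\geq10L$.
\end{proof}

\appendix
\section{Proof of Theorem \ref{thm:dich}}

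Steps 3 and 4 below adapt the exploration of \cite{DERST} to local models, and Step 5 is the merging argument of \cite{BT}. All constants depend only on $d$ and $\eta$.

Step 1: The first alternative. Let $\vartheta_n(t)$ be the probability of $A=\{\La_0\lr\La_n^c\}$ when blocks are closed with intensity $\eta/2+t$, $0\leq t\leq\eta/2$. We apply the OSSS inequality to the pairs consisting of $\xi_z$ and the mark at $z$. Such a pair affects only $\La_{11}(z)$. Its influence is therefore at most twice the probability that $A$ occurs but fails when $\La_{11}(z)$ is closed. By Russo's formula the influences sum to at most $-2\vartheta_n'$. Exploring the clusters that meet a sphere of cells with uniformly chosen radius in $\{1,\dots,n\}$ gives revealments at most $Cn^{-1}\sum_{j=0}^n\vartheta_j$. So Lemma \ref{le:men} applies with $\sigma=1$ and $\tau=\eta/2$. Let $b_0$ be the resulting constant.

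A constant $n_0$ will be fixed in Step 2. Suppose that $\vartheta_{n_0}(0)\leq b_0$. Then $\P(\La_n\lr\La_{2n}^c\text{ in }\omega^-)\leq Cn^d\vartheta_n(\eta/2)$ is as small as we wish at a scale $n$ depending only on $d$ and $\eta$. A Peierls estimate at this scale gives the first alternative. From now on we assume $\vartheta_n(0)>b_0$ for all $n\leq n_0$. We write $\omega'$ for the configuration in which blocks are closed with intensity $\eta/2$.

Step 2: Boxes have long arms. Put $\eta_1=\eta/4$ and $\delta_2=\eta_1/8$. Choose $J$ with $(1-\eta_1)^J\leq\delta_2$, and let $\delta_1=\delta_2^2(\eta/2)^J$. Let $G:\mathbb N\to\mathbb N$ be a function, to be specified in Step 5 in terms of $d$ and $\eta$ only. We claim that for a suitable $n_0$ there is $m\leq n_0$ with
\begin{align}\label{eq:plateau}
\P(\La_m\lr\La_{G(m)}^c\text{ in }\omega')\geq1-\delta_1 .
\end{align}
Say that a cell $z$ has a $p$-arm if $z\lr\La_p(z)^c$ in $\omega'$. For $p\leq n_0$ these events have probability at least $b_0$ and range of dependence at most $Cp$. By Chebyshev's inequality there is $m(p)\geq p$, depending only on $p$, $d$, and $\eta$, such that with probability at least $1-\delta_1/2$ a fraction at least $b_0/2$ of the cells in $\La_{m(p)}$ have a $p$-arm.

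Let $p_1=1$ and $p_{i+1}=m(p_i)+G(m(p_i))$. Put $i_0=\lceil4/(\delta_1b_0)\rceil$ and $n_0=p_{i_0+1}$. For some $i\leq i_0$ we have $\vartheta_{p_i}(0)-\vartheta_{p_{i+1}}(0)\leq\delta_1b_0/4$. Take $m=m(p_i)$. By Markov's inequality, with probability at least $1-\delta_1/2$, a fraction less than $b_0/2$ of the cells in $\La_m$ have a $p_i$-arm but no $p_{i+1}$-arm. So with probability at least $1-\delta_1$ some cell of $\La_m$ has a $p_{i+1}$-arm. This proves \eqref{eq:plateau}.

Step 3: Reduction to an exploration. Take four independent families of marks $\zeta^1,\dots,\zeta^4$ of intensity $\eta_1$. A mark at $z$ opens $\La_4(z)$ for $\zeta^1$, the block $\La_{11}(z)$ for $\zeta^3$, and the cell $z$ for $\zeta^2$ and $\zeta^4$. Let $\omega^{(j)}$ be $\omega$ enlarged by $\zeta^1,\dots,\zeta^j$. We may assume $\omega^{(4)}\subset\omega^+$. We show that there is $c(m)>0$, not depending on $G$, such that for $M<n\leq G(m)/2$,
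\begin{align}\label{eq:surface}
\P(\La_M\nlr\La_n^c\text{ in }\omega^{(3)})\leq e^{-\eta_1t/2},\qquad t=\lfloor c(m)M^{d-1}\rfloor .
\end{align}
Let $S$ consist of $\La_M$ and the cells met by the $\omega^{(3)}$-clusters that meet $\La_M$. Let $\Gamma$ consist of $\La_n^c$ and the cells met by the $\omega^{(2)}$-clusters that meet $\La_n^c$. The event in \eqref{eq:surface} is $\{S\subset\La_n\}$. Consider
\[
E=\{S\subset\La_n,\ |\Gamma\cap S^{+11}|\geq t\}.
\]
Define $S'$ like $S$, but ignoring the $\zeta^3$-marks in $\Gamma$. A marked block with centre in $\Gamma$ is connected to $\La_n^c$. So on $E$ we have $S'=S$, and no cell of $\Gamma\cap(S')^{+11}$ carries a $\zeta^3$-mark. The sets $\Gamma$ and $S'$ are determined by $\omega^{(2)}$ and the $\zeta^3$-marks outside $\Gamma$. Hence $\P(E)\leq(1-\eta_1)^t$. Therefore \eqref{eq:surface} follows once we know that
\begin{align}\label{eq:touch}
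\P(E\mid S)\geq(1-\eta_1/2)^t\qquad\text{on }\{S\subset\La_n\}.
\end{align}

Step 4: Proof of \eqref{eq:touch}. The value of $S$ is determined by $\omega^{(3)}$ in $S^{+1}$. So the conditioning involves only $\xi$ in $S^{+2}$, $\zeta^1$ in $S^{+5}$, $\zeta^2$ in $S^{+1}$, and $\zeta^3$. Choose $\mu\geq1$ with $(1-\eta_1^{(2m+11)^d})^\mu\leq\delta_2$.

We construct increasing sets $\Gamma_i\subset\Gamma$ and $D_i$, starting from $\Gamma_0=\La_n^c$ and $D_0=\emptyset$. After $i$ steps we will have revealed, in addition, only $\xi$ in $\Gamma_i^{+2}$, $\zeta^1$ in $\Gamma_i$, and $\zeta^2$ in $D_i$, where $|D_i|\leq i\mu(2m+11)^d$. Put $T_i=\Gamma_i\cap S^{+11}$. We stop if $|T_i|\geq t$. It suffices to show that otherwise a further step enlarges $T_i$ with conditional probability at least $1-4\delta_2=1-\eta_1/2$.

On $V=(\Gamma_i^{+3}\cup S^{+10})^c$ the configuration $\omega$ still has its unconditional law. For $\La_m(v)\subset V$ consider the cells met by the clusters of $\omega\cap V$ that meet $\La_m(v)$. Let $n_\Gamma(v)$ be the number of these cells in $\Gamma_i^{+4}$, and $n_S(v)$ the number in $S^{+11}$. Every $\omega$-open path from $\La_m(v)$ to $\La_n^c$ passes through one of the cells counted. If all of them are closed by marks, then $\La_m(v)\nlr\La_n^c$ in $\omega'$. By positive association and \eqref{eq:plateau}, under the unconditional law,
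\[
\P(n_\Gamma(v)<J)\,\P(n_S(v)=0)\leq\P\big(n_\Gamma(v)<J,\ n_S(v)=0\big)\leq\delta_1(\eta/2)^{-J}=\delta_2^2 .
\]
Say that $v$ has \emph{type $\Gamma$} if $\La_m(v)$ meets $\Gamma_i^{+3}$, or if $\La_m(v)\subset V$ and $\P(n_\Gamma(v)<J)\leq\delta_2$. Say that it has \emph{type $S$} if $\La_m(v)\subset V$ and $\P(n_S(v)=0)\leq\delta_2$. Every $v$ with $\La_m(v)\cap S^{+10}=\emptyset$ has at least one of these types.

There are $(2M+1)^{d-1}$ lines of cells in direction $e_1$ through $\La_M$. Each cell of $D_i\cup T_i$, and each line, is within distance $2m+10$ of at most $(4m+21)^{d-1}$ of them. Since $i<t$ and $|T_i|<t$, for small $c(m)$ we can select $\mu$ lines at distance more than $2m+10$ from each other and from $D_i\cup T_i$.

On each selected line let $v_0$ be the last point such that $\La_m(v_0)$ meets $S^{+11}$. From $v_0$ onwards the boxes avoid $S^{+10}$. Let $v$ be the first point of type $\Gamma$ from $v_0$ onwards. Then $v=v_0$, or $v-e_1$ has type $S$. The $\mu$ boxes $\La_{m+5}(v)$ are disjoint and avoid $D_i\cup S^{+5}$. We reveal $\zeta^2$ in them and add them to $D_i$. With probability at least $1-\delta_2$ one of them is completely marked. We call the first such box the seed, and now write $v$ for its centre.

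Explore the clusters of $\omega\cap V$ that meet the seed. Let $\Gamma_{i+1}$ be the union of $\Gamma_i$, the seed, and the cells met by these clusters. This reveals $\xi$ only in $\Gamma_{i+1}^{+2}$. Two things remain to be checked.

First we need $\Gamma_{i+1}\subset\Gamma$. If $\La_m(v)$ meets $\Gamma_i^{+3}$, the seed contains a cell of $\Gamma_i$ and this is automatic. Otherwise, with probability at least $1-\delta_2$, the explored clusters meet at least $J$ cells $y\in V\cap\Gamma_i^{+4}$. These cells lie in $\Gamma_{i+1}\setminus\Gamma_i$, and their $\zeta^1$-marks have not been revealed. With probability at least $1-\delta_2$ one of them is marked. The open block $\La_4(y)$ then contains $y$ and a cell of $\Gamma_i$, so $\Gamma_{i+1}\subset\Gamma$.

Second we need a new cell in $T_{i+1}$. If $v=v_0$, the seed contains a cell of $S^{+11}$, which is not in $T_i$ by the choice of the line. Otherwise the seed contains $\La_m(v-e_1)$, and $v-e_1$ has type $S$. So with probability at least $1-\delta_2$ the explored clusters meet a cell of $V\cap S^{+11}$, which is not in $\Gamma_i$.

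The step therefore fails with probability at most $4\delta_2$. This proves \eqref{eq:touch}.

Step 5: Merging the arms. Let $n=n(m)$ be large, $M=\lceil(\log n)^{2/3}\rceil$, and $G(m)=10n$. For each cell $x$ let $\pi_x$ be an $\omega^{(3)}$-open path from $\La_M(x)$ to $\La_{5n}(x)^c$, stopped at its first exit, if there is one. We choose it by a fixed rule from $\omega^{(3)}$ in $\La_{5n+1}(x)$. Call $z\in n\Z^d$ \emph{good} if $\pi_x$ exists for all $x\in\La_{2n}(z)$, and the paths $\pi_x$, $x\in\La_n(z)$, lie in one cluster of $\omega^{(4)}\cap\La_{8n}(z)$. We show that the probability of being good is as close to $1$ as we wish if $n$ is large in terms of $m$, $d$, and $\eta$.

Take $z=0$. Since $d\geq3$, \eqref{eq:surface} shows that all the required paths exist with probability tending to $1$. Condition on $\omega^{(3)}$. Let $I=\lceil d\log_2(4n+1)\rceil$. The family $\zeta^4$ dominates the union of $I$ independent families of intensity $\eta_1/I$, which we add one at a time. After $i$ rounds, partition the points $x\in\La_{2n}$ into classes according to the connections between their paths in $\La_{8n}$. Let $U_i$ be the number of classes that contain a point of $V_i=\La_{2n-i\lfloor n/I\rfloor}$.

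Suppose that after $i$ rounds at least two classes contain a point of $V_{i+1}$, and let $\mathcal A$ be one of them. There are at least $cn/(IM)$ spheres of cells between $V_{i+1}^{+M}$ and $V_i$, at mutual distance $3M$. Each is crossed by a path of $\mathcal A$ and by a path of another class. Each sphere is connected, and for each of its cells $x$ the path $\pi_x$ meets $\La_M(x)$. So each sphere contains a cell $x$ such that $\La_{M+1}(x)$ meets both a path of $\mathcal A$ and a path of another class counted in $U_i$.

In the next round, marks along a chain of at most $CM$ cells in this box join the two classes with probability at least $(\eta_1/I)^{CM}=n^{-o(1)}$. These attempts are independent for different spheres. So, except with probability $e^{-\sqrt n}$, the class $\mathcal A$ merges with another class counted in $U_i$. By a union bound, with probability tending to $1$ we have $U_{i+1}\leq\max(1,U_i/2)$ for all $i$. As $U_0\leq2^I$ and $V_I\supset\La_n$, the origin is then good.

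Conclusion: Goodness has bounded range of dependence on the coarse lattice $n\Z^d$. Neighbouring good points share a path $\pi_x$, so their clusters are connected. We fix $n(m)$ so large that the Peierls estimate applies to bad points. This fixes $G$, and with it $n_0$. In particular $m$ and $n(m)$ are bounded in terms of $d$ and $\eta$.

Write $n',M'$ for the parameters in the second alternative. We may assume that the two boxes are disjoint and that $M'\geq Cn$, since otherwise the bound is trivial. Consider the box of coarse points $z$ with $\La_{8n}(z)\subset\La_{5n'/2}$. Choose cubes $Q_1,Q_2$ of coarse points, of side at least $cM'/n$, at distance at least $3n$ from the complements of $\La_{M'}(x)$ and $\La_{M'}(y)$ respectively. Let $\mathcal S$ be the union of $Q_1$ and the clusters of good points in the coarse box that meet $Q_1$ or are adjacent to it. If $\mathcal S$ meets $Q_2$, then $\La_{M'}(x)\lr\La_{M'}(y)$ in $\omega^+\cap\La_{5n'/2}$.

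Otherwise let $\mathcal D$ be the component of the complement of $\mathcal S$ in the coarse box that contains $Q_2$. The points of $\mathcal D$ adjacent to $\mathcal S$ are bad. They form a $*$-connected set, because $\mathcal D$ and its complement in the box are both connected \cite{Tim}. By the isoperimetric inequality in a box \cite{BL}, there are at least $c(M'/n)^{d-1}$ of them. A Peierls estimate bounds the probability of such a set by $C(n')^d\exp(-c(M')^{d-1})$. This is the second alternative. \qed

\end{document}
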